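\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{theoremE}{Theorem E}

\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\an}{\mathfrak a}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\operatorname{id}}
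\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Anomalies of Lie group symmetries\\ and massless degrees of freedom on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Many 't~Hooft anomalies are compatible with a spectral gap, because topological order can absorb them. Witten's $SU(2)$ anomaly is expected to force massless degrees of freedom, whatever the interactions. We prove this for quantum lattice systems. To a locality-preserving action of a connected Lie group $G$ in $d$ spatial dimensions we attach a character of $\pi_{d+1}(G)$ which obstructs gauging. If this character is nontrivial on a torsion element, then every ground state of every symmetric Hamiltonian is gapless. More precisely, near every point there is spectral weight at least $\eps^{2p}$ below energy $\eps$. For translation-invariant Hamiltonians, the entropy density at low temperature $T$ is at least $T^{p-1}$. The exponent $p$ depends only on $d$. No effective field theory is assumed, and symmetry breaking, topological order and fracton order are all allowed. We compute the anomaly for symmetries acting on fermionic bands. The two-node Weyl semimetal has an exact $SU(2)$ symmetry with Witten's anomaly, so no symmetric interaction can gap it. We also prove a two-dimensional version for anomalies involving an antiunitary symmetry.
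\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We first describe the mathematical problem and the idea of its solution, and then turn to the physics behind it.

Let a group $G$ act on the observables of a lattice system by automorphisms which preserve locality. Kapustin and Xu \cite{KX} attach to such an action a homotopy class of maps out of $BG$, its anomaly, and prove that it obstructs gauging. The construction is kinematic: no Hamiltonian enters it. It also treats $G$ as a discrete group; for connected Lie groups with their topology, \cite{KX} offers only a relative notion. The question which motivates the study of anomalies is dynamical. \emph{What does an anomaly imply about the Hamiltonians which commute with the action?}

We answer it for a class of anomalies of connected Lie groups. A map $S^{d+1}\to G$ gives a sphere of automorphisms, which we regard as a family of loops. Each loop has a generator which is a sum of local terms. Keeping the terms in a half-space and integrating, one gets a $d$-sphere of automorphisms localized near a hyperplane. After $d$ such steps there remains a loop of inner automorphisms. It lifts canonically to a path of unitaries from $1$ to a scalar, and this scalar is the anomaly.

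The result does not depend on how the generators are divided into local terms. A Hamiltonian with few low-energy states supplies a division for which all the resulting unitaries cost almost no energy. On the other hand, if the anomaly is nontrivial on a torsion element, then for \emph{every} state one of these unitaries has expectation value zero. It therefore creates an excitation of almost no energy in a bounded region. Doing this independently in many regions produces entropy.

The physical background is 't~Hooft's anomaly matching \cite{tHooft}. Perturbative anomalies are visible in correlators of currents, and require massless particles. Anomalies of finite order are subtler. The group cohomology anomalies of a finite group can always be matched by a gapped, topologically ordered phase when $d\geq2$ \cite{WWW}, and theorems of Lieb-Schultz-Mattis type \cite{LSM,Hastings} leave the same possibility open. However, there are field-theoretic arguments that no topological field theory carries the $SU(2)$ anomaly of Witten \cite{Witten,GHOTY,CO}, or certain anomalies in $2+1$ dimensions which involve time reversal \cite{WS,WNMXS}. This is called \emph{symmetry-enforced gaplessness}.

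These arguments assume that a gapped system is described by a topological field theory. For lattice Hamiltonians this is unproved, and in three dimensions fracton phases show that it is false. The arguments also give no lower bound on the number of low-energy states. The theorems below apply to all short-range Hamiltonians. They show that, up to the value of an exponent, an anomalous system has at least as many low-energy states as a gas of massless particles.

\section{Summary of main results}\label{sec:summary}

Throughout, a lattice system consists of spins and fermions on $\ZZ^d$, $d\geq1$, with on-site algebras of bounded dimension. Hamiltonians and symmetry generators are sums of terms whose tails decay faster than any power (Section~\ref{sec:setup}). $G$ is a connected Lie group, and $\rho$ is a smooth action of $G$ (Definition~\ref{def:family}). A Hamiltonian is \emph{symmetric} if its time evolution commutes with $\rho$. For compact $G$, any Hamiltonian can be made symmetric by averaging.

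\medskip\noindent
\textbf{The anomaly.}

\begin{theoremA}[Theorem~\ref{thm:anomaly}]
A smooth action determines a homomorphism $\an_\rho\colon\pi_{d+1}(G)\to U(1)$. It is multiplicative under stacking. It is trivial if $\rho$ can be truncated to a smooth action on a half-space, and in particular if $\rho$ is on-site.
\end{theoremA}

We say that $\rho$ has a \emph{global anomaly} if $\an_\rho$ is nontrivial on some element of finite order. For odd $d$ the group $\pi_{d+1}(G)$ is finite, so this just means $\an_\rho\neq1$. The property is unaffected by adding degrees of freedom on which $G$ acts on-site.

\medskip\noindent
\textbf{Anomaly matching.}
For a ground state $\psi$, let $\Omega$ be its GNS vector and $\Pi_\eps$ the spectral projection of the GNS Hamiltonian onto $[0,\eps]$. The state is \emph{gapped} if $\Pi_\eps$ is the projection onto $\Omega$ for some $\eps>0$. This includes gapped states which break symmetries or have topological or fracton order.

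\begin{theoremB}[Theorem~\ref{thm:ground}]
There is a number $p$, depending only on $d$, with the following property. Let $\rho$ have a global anomaly and let $H$ be symmetric. Then for all sufficiently small $\eps$, every ground state $\psi$ of $H$ and every site $z$, there is an observable $b$ supported within distance $\eps^{-p}$ of $z$ such that
$$
\|b\|\leq1,\qquad \bigl\|\Pi_\eps\bigl(b-\psi(b)\bigr)\Omega\bigr\|\geq\eps^{p}.
$$
In particular, $H$ has no gapped ground state.
\end{theoremB}

Translation invariance is not assumed here. Since $z$ is arbitrary, the anomaly cannot be matched by gapless surfaces or by rare regions.

\begin{theoremC}[Theorem~\ref{thm:thermal}]
There is a number $p$, depending only on $d$, with the following property. Let $\rho$ have a global anomaly and let $H$ be symmetric and translation-invariant. Then its free energy density satisfies
$$
f(0)-f(T)\geq T^{p}
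$$
for all sufficiently small $T$. Every translation-invariant equilibrium state at such a temperature has entropy density at least $T^{p-1}$.
\end{theoremC}

For comparison, massless relativistic particles give $f(0)-f(T)\sim T^{d+1}$, while massive particles give an exponentially small difference.

\medskip\noindent
\textbf{Examples.}
Let $Sp(n)$ be the compact symplectic group, so that $Sp(1)=SU(2)$. A \emph{band action} of $Sp(n)$ acts in the fundamental representation on a band of fermionic modes and trivially on its complement (Definition~\ref{def:band}). For $d=2,3$ it has an index $\nu\in\ZZ/2$, the strong invariant familiar from topological insulators.

\begin{theoremD}[Theorem~\ref{thm:3d}, Proposition~\ref{prop:weyl}]
Let $d=3$. A band action has a global anomaly if and only if $\nu=1$. It admits a symmetric Hamiltonian with a gapped ground state, after adding on-site degrees of freedom, if and only if $\nu=0$. The Weyl semimetal with Bloch Hamiltonian
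\begin{equation}\label{eq:weyl}
h(k)=\sin k_1\,\sigma_1+\sin k_2\,\sigma_2+(2-\cos k_1-\cos k_2-\cos k_3)\,\sigma_3
\end{equation}
is symmetric under a band action of $SU(2)$ which contains charge conservation and has $\nu=1$.
\end{theoremD}

\begin{theoremE}[Theorem~\ref{thm:ground}, Corollary~\ref{cor:2d}]
Suppose only that $\an_\rho\neq1$. Then the conclusion of Theorem~B holds for all ground states which are invariant under a given antiunitary symmetry commuting with $\rho$. This applies to $Sp(n)$ acting on $2n$ copies of a two-dimensional band of odd Chern number, together with particle-hole conjugation.
\end{theoremE}

We do not compute the exponent $p$. The converse of Theorem~B is proved only for three-dimensional band actions. Our examples are fermionic, and their symmetries have rapidly decaying tails.

\subsection*{Relation to prior work}

The cutting procedure goes back to Else and Nayak \cite{EN}. Our version is a counterpart, for smooth families, of adjoining half-spaces one at a time in the \v{C}ech-Loday construction \cite{KX}, and of the iterated blends of \cite{CGT}. The anomalies of \cite{KX,CGT} obstruct gauging and, in \cite{CGT}, symmetric short-range entangled states. Kapustin and Sopenko \cite{KSchains} proved that anomalies of spin chains obstruct symmetric gapped ground states; in one dimension there is no topological order to exclude.

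The division of a generator into state-preserving local terms in Section~\ref{sec:adapted} is due to Kitaev \cite{KitaevAnyons} and to Kapustin and Sopenko \cite{KSNoether}, and uses the filter of Hastings \cite{Hastings}. In \cite{KSNoether} it yields real-valued invariants of gapped states, which do not see torsion. We apply it at the level of the group, and without a gap. Perturbative anomalies are subject to no-go theorems when the on-site algebras are finite-dimensional \cite{FX,KSchains,Liu}, and are not considered here.

Gioia and Thorngren \cite{GT} recognized the Weyl semimetal as a lattice model of Witten's anomaly. They found exact symmetries which generate an Onsager algebra and reduce to $SU(2)$ at low energies. The compact symmetry used below is a spectrally flattened pairing charge of the same kind. Anomalies of non-on-site symmetries of free fermions, and their consequences for quadratic Hamiltonians, are studied in \cite{Free}. The absence of gapped phases in Theorems~D and~E was predicted from field theory in \cite{GHOTY,CO} and \cite{WS,WNMXS}, respectively. We know of no earlier proof for general interacting lattice Hamiltonians, nor of an earlier bound like Theorem~C.

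\subsection*{Reading guide}

Section~\ref{sec:setup} fixes the analytic setting, and Section~\ref{sec:anomaly} defines the anomaly. Section~\ref{sec:adapted} contains the main construction, which is applied to ground states and equilibrium states in Section~\ref{sec:matching}. The computations in Section~\ref{sec:examples} can be read directly after Section~\ref{sec:anomaly}. Two auxiliary lemmas are proved in the appendices.

\section{Almost local symmetries}\label{sec:setup}

\subsection{Observables and interactions}

Each site $x\in\ZZ^d$ carries the tensor product of a matrix algebra and the algebra of finitely many fermionic modes. Let $\CA$ be the quasi-local $C^*$-algebra, graded by fermion parity, and $\CA(Z)$ the subalgebra supported in $Z$. Let $\tr$ be the tracial state and $E_Z\colon\CA\to\CA(Z)$ the trace-preserving conditional expectation; one has $E_ZE_{Z'}=E_{Z\cap Z'}$ \cite{AM}. We use the $\ell^\infty$-metric, with balls $B_r(x)$, and put $\br r=1+|r|$. An element $a$ is \emph{almost local} if all the norms
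$$
\|a\|_{x,k}=\|a\|+\sup_{r\geq0}\br r^k\,\|a-E_{B_r(x)}a\|,\qquad k=0,1,\ldots,
$$
are finite. An \emph{observable} is an even almost local element.

An \emph{interaction} is a family $F=(F_x)$ of self-adjoint observables such that $\|F\|_k=\sup_x\|F_x\|_{x,k}<\infty$ for all $k$. It defines the derivation $\delta_F=i\sum_x[F_x,\cdot\,]$. A continuous path of interactions $F(t)$ has a \emph{flow} $\alpha_{s,t}\in\Aut\CA$, determined by
$$
\alpha_{s,s}=\id,\qquad \partial_t\alpha_{s,t}=\alpha_{s,t}\,\delta_{F(t)},\qquad \partial_s\alpha_{s,t}=-\delta_{F(s)}\,\alpha_{s,t}.
$$
A \emph{Hamiltonian} is a time-independent interaction $H$. Its flow is denoted $\tau_t$.

\begin{lemma}[Locality estimates]\label{lem:LR}
For every $k$ there are $k'$ and $C$, depending only on $k$ and $d$, such that
\begin{align}
\|[a,b]\|_{x,k}&\leq C\br{x-y}^{-k}\|a\|_{x,k'}\|b\|_{y,k'}\quad\text{if $a$ or $b$ is even},\label{eq:comm}\\
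\|\alpha_{s,t}(a)\|_{x,k}&\leq C\bigl(1+|t-s|\sup\|F\|_{k'}\bigr)^{2k}\|a\|_{x,k}.\label{eq:LR}
\end{align}
\end{lemma}

Estimates of this kind are standard \cite{NSY,KSNoether}. The polynomial dependence on $F$ matters here, so a proof is given in Appendix~\ref{app:LR}. We call an operation \emph{tame} if each seminorm of its output is bounded by a polynomial in finitely many seminorms of its input. The polynomial may depend only on $d$ and on the seminorm.

\subsection{Localized derivations}

Let $Y\subseteq\RR^d$ be nonempty. An interaction is \emph{localized on $Y$} if the seminorms
\begin{equation}\label{eq:seminorms}
\sup_x\br{\dist(x,Y)}^k\|F_x\|_{x,k}
\end{equation}
are finite. Let $\fD(Y)$ be the space of derivations defined by such interactions, and put $\fD=\fD(\RR^d)$. Translating $Y$ does not change $\fD(Y)$. Different interactions may define the same derivation, but there is a preferred choice.

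\begin{lemma}\label{lem:kappa}
There is a linear map $\kappa$ from $\fD$ to interactions with traceless terms such that $\delta_{\kappa(\delta)}=\delta$. If $F$ is localized on $Y$, then so is $\kappa(\delta_F)$, and $F\mapsto\kappa(\delta_F)$ is tame.
\end{lemma}

\begin{proof}
Enumerate the sites. Let $E_{\geq x}$ and $E_{>x}$ be the conditional expectations onto the corresponding final segments, and put
$$
\kappa(\delta_F)_x=\sum_y(E_{\geq x}-E_{>x})F_y .
$$
The summand is almost local at $y$ and has norm $O(\br{x-y}^{-\infty})$. This gives the bounds and the statement about localization. For fixed $y$ the sum over $x$ telescopes to $F_y-\tr F_y$, so $\kappa(\delta_F)$ defines $\delta_F$.

It remains to see that the formula depends only on $\delta_F$. On even elements, $E_{\{x\}^c}$ is the average of $\Ad_v$ over a finite group of homogeneous unitaries spanning $\CA(\{x\})$. Hence $\kappa(\delta)_x$ is the average of $-iE_{\geq x}\bigl(\delta(v)v^*\bigr)$.
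\end{proof}

We give $\fD(Y)$ the seminorms \eqref{eq:seminorms} of $\kappa(\delta)$. Since $\alpha\delta_F\alpha^{-1}=\delta_{\alpha(F)}$, conjugation by a flow preserves $\fD(Y)$ and is tame.

\begin{definition}[Smooth families]\label{def:family}
Let $M$ be a connected manifold, possibly with corners. A map $\alpha\colon M\to\Aut\CA$ which takes the value $\id$ is a \emph{smooth family localized on $Y$} if there is a smooth $\fD(Y)$-valued one-form $\theta$ such that $\alpha_{m(s)}^{-1}\alpha_{m(t)}$ is the flow of $\theta(\dot m)$ for every smooth path $m$. We write $\theta=\alpha^{-1}d\alpha$. The seminorms of $\alpha$ are those of $\theta$ and its derivatives. A \emph{smooth action} is a homomorphism $\rho\colon G\to\Aut\CA$ which is a smooth family.
\end{definition}

If $\delta(m,t)\in\fD(Y)$ is smooth, then its flow $\beta_{0,t}(m)$ is a smooth family localized on $Y$, and depends tamely on $\delta$. This follows from Lemma~\ref{lem:LR} and repeated use of Duhamel's formula
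\begin{equation}\label{eq:duhamel}
\beta_{0,t}^{-1}\,\partial_m\beta_{0,t}=\int_0^t\beta_{s,t}^{-1}\,\partial_m\delta(m,s)\,\beta_{s,t}\,ds .
\end{equation}

An \emph{antiunitary symmetry} is an antilinear $*$-automorphism $\Theta$ which preserves parity, squares to the identity on even elements, and satisfies $\|\Theta^{\pm1}a\|_{x,k}\leq C_k\|a\|_{x,k}$. Conjugation by $\Theta$ is an involution of $\fD(Y)$, sending $\delta_F$ to $\delta_{-\Theta F}$. A state $\psi$ is $\Theta$-invariant if $\psi(\Theta a)=\overline{\psi(a)}$.

\section{The anomaly of a Lie group action}\label{sec:anomaly}

\subsection{Cuts and descent}

Fix a site $z$ and use it as the origin. Put
$$
Y_0=\RR^d,\qquad Y_j=\{x_1=\dots=x_j=0\},\qquad Y_j^{\pm}=Y_{j-1}\cap\{\pm x_j\geq0\}.
$$
The distance to $Y_j$ is the larger of the distances to $Y_j^-$ and $Y_j^+$. By Lemma~\ref{lem:kappa},
\begin{equation}\label{eq:meet}
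\fD(Y_j^-)\cap\fD(Y_j^+)=\fD(Y_j),
\end{equation}
with equivalent seminorms. Let $I=[0,1]$, and let $P$ be a point or an interval. A family on $P\times I^m$ is \emph{based} if it equals $\id$ near $P\times\partial I^m$.

\begin{definition}[Cuts]\label{def:cut}
Let $\alpha$ be a based family on $P\times I^m$, $m\geq2$, localized on $Y_{j-1}$. Let $t$ be the last coordinate and $\delta=\alpha^{-1}\partial_t\alpha$. A \emph{cut} of $\alpha$ is a smooth function $\delta'$ on $P\times I^m$ with values in $\fD(Y_j^-)$, vanishing near $P\times\partial I^m$, such that $\delta-\delta'$ is smooth with values in $\fD(Y_j^+)$. The \emph{descendant} $\partial\alpha$ is the flow of $\delta'$ from $t=0$ to $t=1$.

A \emph{cutting rule} is a continuous linear map $c\colon\fD(Y_{j-1})\to\fD(Y_j^-)$ such that $1-c$ maps continuously to $\fD(Y_j^+)$. It defines the cut $\delta'=c(\delta)$.
\end{definition}

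One cutting rule keeps the terms of $\kappa(\delta)$ with $x_j<0$. The cuts of a given family form a convex set.

\begin{lemma}\label{lem:descent}
The descendant is a based family on $P\times I^{m-1}$ localized on $Y_j$. It depends tamely on $\alpha$, $\delta'$ and $\delta-\delta'$.
\end{lemma}

\begin{proof}
The flow $\beta$ of $\delta'$ is a smooth family localized on $Y_j^-$. The product $\beta\alpha^{-1}$ is the flow of $\alpha(\delta'-\delta)\alpha^{-1}$, so it is a smooth family localized on $Y_j^+$. The two families agree at $t=1$, where $\alpha=\id$. Now apply \eqref{eq:meet}.
\end{proof}

Start with a based family on $P\times I^{d+1}$ and descend $d$ times. The result is a based family $\beta(r,s)$ on $P\times I$ localized at $z$. Thus $\beta^{-1}\partial_s\beta=i[h,\cdot\,]$ for a unique traceless self-adjoint observable $h$, namely the sum of the terms of $\kappa(\beta^{-1}\partial_s\beta)$. Define unitary observables by
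\begin{equation}\label{eq:u}
\partial_su=iuh,\qquad u(r,0)=1 .
\end{equation}
We call $u$ the \emph{terminal family}. It depends tamely on $h$, as one sees by comparing \eqref{eq:u} with the same equation for $E_{B_R(z)}h$. Since $\Ad_u=\beta$, the unitary $u(r,1)$ is a scalar. It is independent of $r$, because
\begin{equation}\label{eq:constant}
u(r,1)^*\,\partial_ru(r,1)=\tr\bigl(u(r,1)^*\,\partial_ru(r,1)\bigr)=i\int_0^1\tr(\partial_rh)\,ds=0 .
\end{equation}

\subsection{Definition of the anomaly}

\begin{definition}[Anomaly]\label{def:anomaly}
Represent $\xi\in\pi_{d+1}(G)$ by a smooth map $g\colon I^{d+1}\to G$ which equals $1$ near the boundary. Let $u$ be a terminal family of $\rho\circ g$. The \emph{anomaly} of $\rho$ on $\xi$ is $\an_\rho(\xi)=u(1)\in U(1)$.
\end{definition}

A \emph{truncation} of $\rho$ is a smooth action $\rho'$ localized on $Y_1^-$ such that $\rho^{-1}d\rho-\rho'^{-1}d\rho'$ takes values in $\fD(Y_1^+)$. In the language of \cite{KX}, it is a smooth action of the gauge transformations which are constant on a half-space and trivial elsewhere.

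\begin{theorem}\label{thm:anomaly}
$\an_\rho$ is a homomorphism, independent of $z$, of the representatives and of the cuts. One has $\an_{\rho\otimes\tilde\rho}=\an_\rho\,\an_{\tilde\rho}$. If $\rho$ has a truncation, then $\an_\rho=1$.
\end{theorem}

\begin{proof}
The spaces $\fD(Y_j^\pm)$ do not depend on $z$. Consider two representatives with two sequences of cuts, and join the representatives by a smooth homotopy over $P=I$ which is stationary near its ends. At each step the cuts given at the ends extend to a cut over $P$: patch them with the cut defined by $\kappa$, using a partition of unity on $P$. By \eqref{eq:constant} the two values of the anomaly agree.

Descent by cutting rules commutes with concatenation in the coordinate $s$, and concatenation multiplies the scalars $u(1)$. Thus $\an_\rho$ is a homomorphism. For a stacked system, the sums of cuts are cuts, and the terminal family is the product of the two terminal families. Finally, if $\rho'$ is a truncation, the generator of $\rho'\circ g$ in the direction $t$ is a cut of $\rho\circ g$. Its descendant is the identity.
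\end{proof}

\subsection{Zeros of expectation values}

The anomaly enters the rest of the general theory only through the following lemma.

\begin{lemma}\label{lem:zeros}
Let $\an_\rho(\xi)\neq1$, and let $g$ represent $\xi$.
\begin{enumerate}
\item Suppose that $N\xi=0$ with $N\geq1$. Let $\tilde g\colon I\times I^{d+1}\to G$ be a smooth based homotopy from the $N$-fold concatenation of $g$ in the coordinate $s$ to the constant map. Let $u$ be the terminal family of $\rho\circ\tilde g$ for any cutting rules. Then for every state $\phi$ the function $\phi(u(r,s))$ has a zero.
\item Suppose that an antiunitary symmetry $\Theta$ commutes with $\rho$. Let $u$ be the terminal family of $\rho\circ g$ for cutting rules which commute with conjugation by $\Theta$. Then for every $\Theta$-invariant state $\phi$ the function $\phi(u(s))$ has a zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $u=1$ on the sides $s=0$ and $r=1$ of the square, and by \eqref{eq:constant} also on the side $s=1$. If $\phi(u)$ has no zero, the loop $s\mapsto\phi(u(0,s))$ has winding number zero. But $u(0,s+1/N)=\an_\rho(\xi)\,u(0,s)$. So the argument of $\phi(u(0,s))$ changes by the same amount $\vartheta$ on each of the $N$ subintervals, and $e^{i\vartheta}=\an_\rho(\xi)$. Then $N\vartheta=0$ gives $\an_\rho(\xi)=1$, a contradiction.

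(2) All descendants commute with $\Theta$. By uniqueness of the traceless generator, $\Theta(ih)=ih$, and hence $\Theta u=u$. So $\phi(u(s))$ is real. It runs from $1$ to $\an_\rho(\xi)$, which must be $-1$.
\end{proof}

\section{Cuts adapted to a Hamiltonian}\label{sec:adapted}

\subsection{Moderate and negligible sequences}

Theorems B and C are proved by contradiction, from a sequence of counterexamples with growing exponents. The following bookkeeping, borrowed from Colombeau's theory of generalized functions \cite{Colombeau}, avoids tracking these exponents.

Suppose that for each $n$ we are given a lattice system on $\ZZ^d$, a Hamiltonian $H$, a $\tau$-invariant state $\psi$, a site $z$ and a number $\lambda\geq1$, with $\lambda\to\infty$ as $n\to\infty$. The index $n$ is suppressed.

\begin{definition}
A sequence of numbers is \emph{moderate} if it is $O(\lambda^p)$ for some $p$, and \emph{negligible} if it is $O(\lambda^{-p})$ for every $p$. We write $\approx$ for equality up to a negligible sequence. A sequence of observables $a$ is moderate if $\|a\|_{z,k}$ is moderate for each $k$. Moderate sequences of interactions, derivations and smooth families are defined in the same way from their seminorms.
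\end{definition}

We assume that $H$ is moderate. Tame operations preserve moderateness. Two further facts will be used repeatedly.

First, estimates are automatically uniform. If a quantity is negligible for every moderate sequence of inputs, then so is its supremum over any collection of inputs with common moderate bounds. To see this, choose a nearly maximizing input for each $n$.

Second, let $F$ and $a$ be moderate, and suppose that $\psi([F_x,a])\approx0$ for every sequence of sites with $|x-z|$ moderate. Then
\begin{equation}\label{eq:sum}
\sum_x|\psi([F_x,a])|\approx0 .
\end{equation}
Indeed, for each $q$ the terms with $|x-z|\leq\lambda^q$ have a negligible sum. By \eqref{eq:comm} the others contribute $O(\lambda^{p-q})$, with $p$ independent of $q$.

\subsection{Filters}

Fix a real even Schwartz function $w$ whose Fourier transform takes values in $[0,1]$, is supported in $[-1,1]$, and equals $1$ at $0$. Let $W$ be the odd function with $W(t)=-\int_t^\infty w$ for $t>0$. Put
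$$
\CJ a=\int w(t)\,\tau_{\lambda t}(a)\,dt,\qquad \CI a=\lambda\int W(t)\,\tau_{\lambda t}(a)\,dt .
$$
Thus $\CJ$ keeps only frequencies of size at most $1/\lambda$. Integration by parts gives
\begin{equation}\label{eq:homotopy}
a=\CJ a+\CI\delta_Ha .
\end{equation}
By \eqref{eq:LR}, $\CJ$ and $\CI$ preserve moderate observables and, acting termwise, moderate localized interactions.

\begin{definition}
A moderate observable $b$ is \emph{inert} if $\psi([b,a])\approx0$ for every moderate observable $a$. A moderate derivation $\delta$ is inert if $\psi(\delta a)\approx0$ for every such $a$. A moderate family $\alpha$ is inert if $\psi(\alpha_ma)\approx\psi(a)$ for every such $a$, uniformly in $m$.
\end{definition}

The scarcity of low-energy states will be expressed by the condition
\begin{equation}\label{eq:Q}
\CJ b\ \text{ is inert for every moderate observable } b. \tag{Q}
\end{equation}
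For an observable $b$ put $\CE(b)=-i\psi(b^*\delta_Hb)$. If $b$ is unitary, this is the energy needed to apply it.

\subsection{The main construction}

\begin{proposition}\label{prop:main}
Assume \eqref{eq:Q}. Let $\alpha$ be a moderate based family on $P\times I^{d+1}$ whose members commute with $\tau$. Then there are cutting rules for which the terminal family $u$ and its derivatives are moderate and
$$
\CE(u)\approx0
$$
uniformly in the parameters. If $\psi$ is invariant under an antiunitary symmetry $\Theta$ with moderate constants $C_k$, the rules can be chosen to commute with conjugation by $\Theta$.
\end{proposition}

\begin{proof}
\emph{The initial generator is inert.} The derivation $\delta=\alpha^{-1}\partial_t\alpha$ commutes with $\CJ$, and $\psi\circ\CJ=\psi$. So, by \eqref{eq:Q} and \eqref{eq:sum},
$$
\psi(\delta a)=\psi(\delta\CJ a)=i\sum_x\psi\bigl([\kappa(\delta)_x,\CJ a]\bigr)\approx0 .
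$$

\emph{The cutting rules.} Put $\tilde H_x=\CJ H_x$. Since $\tau_t$ commutes with $\delta_H$, we have $\delta_{\tilde H}=\delta_H$. For $\delta\in\fD$ and $F=\kappa(\delta)$, define
$$
\Phi(\delta)_x=\CJ F_x-\CI\,\delta(\tilde H_x).
$$
This interaction defines the derivation $\delta$. Indeed, by \eqref{eq:homotopy},
$$
F_x-\CJ F_x=\sum_y\CI\bigl(i[\tilde H_y,F_x]\bigr),\qquad
-\CI\,\delta(\tilde H_y)=\sum_x\CI\bigl(i[\tilde H_y,F_x]\bigr),
$$
and by Lemma~\ref{lem:LR} the double series converges absolutely after taking the commutator with an almost local element. The same lemma shows that $\Phi$ preserves localization and moderateness. Let $c_j(\delta)$ be the derivation defined by the terms of $\Phi(\delta)$ with $x_j<0$. This is a cutting rule.

\emph{The rules preserve inertness.} Let $\delta$ be inert and $|x-z|$ moderate. By \eqref{eq:Q}, the observables $\CJ F_x$ and $\tilde H_x$ are inert. If $b$ is inert, so are $\delta b$ and $\CI b$, because
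$$
\psi([\delta b,a])=\psi(\delta[b,a])-\psi([b,\delta a]),\qquad
\psi([\CI b,a])=-\psi([b,\CI a]).
$$
Hence $\Phi(\delta)_x$ is inert, and $c_j(\delta)$ is inert by \eqref{eq:sum}. In the antiunitary case, replace $c_j$ by its average under conjugation by $\Theta$. This is again a cutting rule which preserves inertness.

\emph{Descent preserves inertness.} The flow $\beta$ of an inert cut $\delta'$ is inert, since
$$
\psi(\beta_{0,1}a)-\psi(a)=\int_0^1\psi\bigl(\delta'(t)\,\beta_{t,1}a\bigr)\,dt .
$$
So the descendant $\alpha'$ is inert, and it is moderate by Lemma~\ref{lem:descent}. We claim that its generators are inert. Along a coordinate line, the function $\chi(t)=\psi(\alpha'_ta)-\psi(a)$ is negligible and $\chi''$ is moderate. For $0<\eta\leq\frac12$ we have $|\chi'|\leq2\eta^{-1}\sup|\chi|+\eta\sup|\chi''|$. Taking $\eta=\lambda^{-q}$ with $q$ arbitrary shows that $\chi'$ is negligible. Since $\chi'=\psi(\alpha'\delta a)\approx\psi(\delta a)$ for $\delta=\alpha'^{-1}\partial_t\alpha'$, the claim follows.

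By induction, the last descendant $\Ad_u$ is moderate and inert, and so is its inverse. Thus $\psi(u^*H_xu)\approx\psi(H_x)$ whenever $|x-z|$ is moderate. Summing over $x$ as in \eqref{eq:sum}, we get
$\CE(u)=\sum_x\psi(u^*H_xu-H_x)\approx0$.
\end{proof}

\section{Anomaly matching}\label{sec:matching}

\subsection{Ground states}

A ground state is a $\tau$-invariant state whose GNS Hamiltonian $\hat H$ is nonnegative. We omit the GNS representation from the notation, so that $\CE(b)=\langle b\Omega,\hat Hb\Omega\rangle$.

\begin{theorem}[Spectral weight in ground states]\label{thm:ground}
There is $p=p(d)$ with the following property. Let $H$ be symmetric under $\rho$, and consider either of two situations:
\begin{enumerate}
\item $\rho$ has a global anomaly, and $\psi$ ranges over all ground states of $H$;
\item $\an_\rho\neq1$, an antiunitary symmetry $\Theta$ commutes with $\rho$, and $\psi$ ranges over the $\Theta$-invariant ground states of $H$.
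\end{enumerate}
Then there is $\eps_0>0$ such that for all $\eps<\eps_0$, all $\psi$ and all $z$, some observable $b\in\CA(B_{\eps^{-p}}(z))$ with $\|b\|\leq1$ satisfies $\|\Pi_\eps(b-\psi(b))\Omega\|\geq\eps^p$.
\end{theorem}

\begin{proof}
Suppose not. Then for each $n$ there are a system, an action and a Hamiltonian for which the assertion with $p=n$ fails at arbitrarily small values of $\eps$. Let $\alpha$ be the family $\rho\circ\tilde g$ or $\rho\circ g$ of Lemma~\ref{lem:zeros}. Enumerate the seminorms of $H$ and $\alpha$, together with the constants of $\Theta$ in the second situation. Choose a value of $\eps$ at which the assertion fails, so small that $\lambda=1/\eps$ exceeds $n$ and the first $n$ of these numbers. Let $\psi$ and $z$ witness the failure. In the resulting sequence $H$, $\alpha$ and $\Theta$ are moderate.

A moderate observable $b$ differs negligibly in norm from $E_{B_{\lambda^n}(z)}b$. Hence the failure of the assertion gives
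\begin{equation}\label{eq:noweight}
\bigl\|\Pi_{1/\lambda}\bigl(b-\psi(b)\bigr)\Omega\bigr\|\approx0 .
\end{equation}
Since $\hat H\geq0$, it follows that $\|(\CJ b-\psi(b))\Omega\|\approx0$. The same holds for $b^*$, and so \eqref{eq:Q} is satisfied.

Let $u$ be given by Proposition~\ref{prop:main}. Then
$$
\|(1-\Pi_{1/\lambda})u\Omega\|^2\leq\lambda\,\CE(u)\approx0 .
$$
Together with \eqref{eq:noweight} for $b=u$, this gives $\|(u-\psi(u))\Omega\|\approx0$. Thus $|\psi(u)|\to1$ uniformly in the parameters, which contradicts Lemma~\ref{lem:zeros}.
\end{proof}

\begin{remark}
A finite number of zero modes is not enough to match the anomaly. If $\psi$ is pure and $\eps$ is fixed, the vectors $(b-\psi(b))\Omega$ in the theorem tend weakly to zero as $z\to\infty$. So $\Pi_\eps$ has infinite rank.
\end{remark}

\subsection{Equilibrium states}

Now let the system and $H$ be translation-invariant. For an even periodic state $\phi$, let $e(\phi)$ and $s(\phi)\geq0$ be the energy and entropy per site. The free energy density is
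$$
f(T)=\inf_\phi\bigl(e(\phi)-Ts(\phi)\bigr),\qquad T\geq0 .
$$
We use the standard fact that for $T>0$ the infimum is attained at a translation-invariant state which satisfies the KMS condition at temperature $T$ \cite{BR,AM}. One may take a limit point of finite-volume Gibbs states averaged over translations. Translation-invariant minimizers are called equilibrium states.

The next lemma converts the conclusion of Lemma~\ref{lem:zeros} into entropy. It is proved in Appendix~\ref{app:entropy}.

\begin{lemma}\label{lem:entropy}
Let $u_1=1,u_2,\ldots,u_K$ be unitaries on a finite-dimensional Hilbert space. Suppose that for every density matrix $\sigma$ there is $k$ with $|\Tr\sigma u_k|\leq\frac12$. Put $\CN_*(\sigma)=K^{-1}\sum_ku_k\sigma u_k^*$. Then every output of the channel $\CN_*^{\otimes m}$ has von Neumann entropy at least $m/16K$.
\end{lemma}

\begin{theorem}[Entropy at low temperature]\label{thm:thermal}
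There is $p=p(d)$ with the following property. If $\rho$ has a global anomaly and $H$ is symmetric and translation-invariant, then $f(0)-f(T)\geq T^p$ for all sufficiently small $T$. Every equilibrium state at such a temperature has $s\geq T^{p-1}$.
\end{theorem}

\begin{proof}
The second assertion follows from the first, since $Ts=e-f(T)\geq f(0)-f(T)$.

Suppose that the first fails. As in the proof of Theorem~\ref{thm:ground}, we get a sequence of systems and of temperatures $T=1/\lambda$ in which $H$ and $\alpha=\rho\circ\tilde g$ are moderate and $f(0)-f(T)<T^n$. Take $z=0$, and let $\psi$ be a KMS equilibrium state at temperature $T/2$. Then
$$
e(\psi)-f(0)\leq\tfrac12Ts(\psi)\leq\tfrac12\bigl(e(\psi)-f(T)\bigr)\leq\tfrac12\bigl(e(\psi)-f(0)+T^n\bigr),
$$
so $e(\psi)\leq f(0)+T^n$. Consequently every even periodic state $\phi$ satisfies
\begin{equation}\label{eq:variational}
e(\phi)-e(\psi)\geq Ts(\phi)-2T^n .
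\end{equation}

\emph{Trial states.} Fix a large number $q$, and put $R=\lceil\lambda^q\rceil$ and $A=\sum_{|x|\leq2R}H_x$. Below, $\Lambda$ denotes a moderate quantity whose exponent is independent of $q$; it may change from line to line.

Let $\CN(a)=\sum_kv_k^*av_k$ be a unital map, with $v_k\in\CA(B_R(0))$ even. Apply all its translates by $8R\,\ZZ^d$ to $\psi$, and call the resulting periodic state $\phi$. Each $H_x$ is within $\Lambda R^{-4d}$ of an element supported in $B_R(x)$. This ball meets at most one translate of $B_R(0)$, and meets none if $\dist(x,8R\,\ZZ^d)>2R$. Therefore \eqref{eq:variational} gives
\begin{equation}\label{eq:trial}
\psi(\CN A-A)\geq(8R)^d\,Ts(\phi)-O(\Lambda R^{-3d}).
\end{equation}

\emph{The state $\psi$ cannot be cooled.} Let $b$ be moderate, and put $b_R=E_{B_R(0)}b$. In \eqref{eq:trial} take
$$
v_1=R^{-d}b_R,\qquad v_2=(1-R^{-2d}b_R^*b_R)^{1/2}.
$$
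For $q$ large these are defined for all large $n$. Since $\|A\|=O(\Lambda R^d)$, expanding the square root gives
$$
\psi(\CN A-A)=R^{-2d}\operatorname{Re}\psi\bigl(b_R^*[A,b_R]\bigr)+O(\Lambda R^{-3d}).
$$
The expectation value on the right differs from $\CE(b)$ by $O(\Lambda/R)$. As $s(\phi)\geq0$, we get $\CE(b)\geq-O(\Lambda/R)$. Since $q$ is arbitrary, the negative part of $\CE(b)$ is negligible.

\emph{Condition \eqref{eq:Q} holds.} Let $L$ be the generator of $\tau$ in the GNS representation of $\psi$, with $L\Omega=0$. Let $\mu_b$ be its spectral measure in the vector $b\Omega$. Then $\CE(b)=\int\omega\,d\mu_b(\omega)$, and the KMS condition reads
$$
d\mu_{b^*}(-\omega)=e^{-2\omega/T}d\mu_b(\omega).
$$
Fix $l>1$. Apply to $b$ a smooth frequency filter which equals $1$ on $[-T,-T^l]$ and is supported in $[-2T,-T^l/2]$. It can be chosen with moderate derivatives, and then the filtered observable is moderate by \eqref{eq:LR}. Its energy is at most $-T^l\mu_b([-T,-T^l])$. By the previous step, $\mu_b([-T,-T^l])\approx0$. The same statement for $b^*$, with the KMS condition, gives $\mu_b([T^l,T])\approx0$.

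Now put $c=\CJ b$. The measure $\mu_{c^*}$ is supported in $[-T,T]$, and by what we have just shown its mass outside $[-T^l,T^l]$ is negligible. The KMS condition gives, for moderate $a$,
$$
|\psi([c,a])|\leq\|a\|\,\bigl\|(1-e^{-2L/T})\,c^*\Omega\bigr\|\leq O\bigl(T^{l-1}\|a\|\,\|c\|\bigr)+\text{negligible}.
$$
Since $l$ is arbitrary, $c$ is inert.

\emph{The contradiction.} Let $u$ be the terminal family given by Proposition~\ref{prop:main}. Its derivatives are moderate. So we can select a moderate number $K$ of its values $u_1=1,u_2,\ldots,u_K$ such that every value of $u$ is within $\frac14$ of one of them.

Replacing $h$ by $E_{B_R(0)}h$ in \eqref{eq:u} gives even unitaries $v_k\in\CA(B_R(0))$ with $v_1=1$ and $\|v_k-u_k\|=O(\Lambda R^{-d-1})$. Let $q$ and then $n$ be large. By Lemma~\ref{lem:zeros}(1), the $v_k$ satisfy the hypothesis of Lemma~\ref{lem:entropy}. Even operators in disjoint cells act on separate tensor factors, so that lemma applies to any finite union of period cells. For $\CN(a)=K^{-1}\sum_kv_k^*av_k$ it gives $(8R)^ds(\phi)\geq1/16K$. On the other hand,
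$$
\psi(\CN A-A)=K^{-1}\sum_k\CE(u_k)+O(\Lambda/R)=O(\Lambda/R).
$$
Thus \eqref{eq:trial} implies $R=O(\Lambda K/T)$. The right side is moderate with an exponent independent of $q$, whereas $R\geq\lambda^q$. For large $q$ this is a contradiction.
\end{proof}

\section{Computations for fermionic bands}\label{sec:examples}

\subsection{Band actions and their anomalies}

Let $\CA$ be generated by Majorana operators $\gamma(v)$, $v\in\ell^2(\ZZ^d;\RR^{2N})$. Let $\CB$ be the real $*$-algebra of translation-invariant operators on this space whose kernels decay faster than any power.

\begin{definition}[Band action]\label{def:band}
Let $\pi\colon M_n(\HH)\to\CB$ be a $*$-homomorphism of real algebras, not necessarily unital. The associated \emph{band action} of $Sp(n)$ is
$$
\rho_g\bigl(\gamma(v)\bigr)=\gamma(O_gv),\qquad O_g=\pi(g)+1-\pi(1).
$$
\end{definition}

This is a smooth action with quadratic generators. The band is the range of $\pi(1)$.

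We recall the facts we need from real $K$-theory \cite{Schroder,KitaevTable}. For a real $C^*$-algebra $B$, the group $KO_{m+1}(B)$ is $\pi_m$ of the stable orthogonal group of $B$. The groups $KO_j(\RR)$ have period $8$, and for $j=0,\ldots,7$ they are
$$
\ZZ,\ \ \ZZ/2,\ \ \ZZ/2,\ \ 0,\ \ \ZZ,\ \ 0,\ \ 0,\ \ 0 .
$$
Those in degrees $1$ and $2$ are generated by $\eta$ and $\eta^2$. Tensoring with $\HH$ shifts degrees by $4$, compatibly with products. The Toeplitz extension of $C^*_\RR(\ZZ)$ by the compact operators $\CK$ gives a split exact sequence
\begin{equation}\label{eq:PV}
0\to KO_j(B)\to KO_j\bigl(B\otimes C^*_\RR(\ZZ)\bigr)\xrightarrow{\ \partial\ }KO_{j-1}(B)\to0
\end{equation}
of modules over $KO_*(\RR)$.

The homomorphism $\pi$ defines a class $[\pi]\in KO_4(C^*_\RR(\ZZ^d))$, and the map it induces on $KO_j(\HH)\cong KO_{j-4}(\RR)$ is multiplication by $[\pi]$. For $d=2,3$ we put
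$$
\nu=\partial^d[\pi]\in KO_{4-d}(\RR)=\ZZ/2 .
$$

\begin{proposition}\label{prop:band}
Let $d=2$ or $3$, and let $\xi$ generate $\pi_{d+1}(Sp(n))$, which is $\ZZ$ or $\ZZ/2$ respectively. Then $\an_\rho(\xi)=(-1)^\nu$.
\end{proposition}

\begin{proof}
The descent can be carried out on single-particle operators. Given a family $O$ localized on $Y_{j-1}$, compress $O^{-1}\partial_tO$ to the half-space $x_j<0$. The corresponding quadratic derivation is a cut. Its flow lifts the path $t\mapsto O$ to the Toeplitz algebra in the variable $x_j$, tensored with $\CK$ in the earlier variables and with $C^*_\RR(\ZZ)$ in the later ones. Taking the endpoint of such a lift is the definition of the boundary map $\partial$.

After $d$ steps we obtain a loop of orthogonal operators which differ from $1$ by rapidly decaying matrices. The class of $\xi$ generates $KO_{d+2}(\HH)\cong KO_{d-2}(\RR)$. So the class of this loop in $KO_2(\CK)=\ZZ/2$ is
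$$
\partial^d\bigl([\pi]\cdot\xi\bigr)=\partial^d[\pi]\cdot\xi .
$$
If $\nu=0$ this vanishes. If $\nu=1$ it is $\eta^2\cdot1$ for $d=2$ and $\eta\cdot\eta$ for $d=3$, and is nonzero.

Truncation to a large box and polar decomposition deform the loop smoothly into some $SO(m)$. By \eqref{eq:constant} this does not change $u(1)$. The traceless generator of a rotation is the usual quadratic element of the Clifford algebra, so $u$ is the lift of the loop to $Spin(m)$. It ends at $-1$ exactly when the loop is not contractible.
\end{proof}

The extension of scalars $\CC\subset\HH$ induces a surjection $KO_{-2}(\CC)=\ZZ\to KO_{-2}(\HH)=\ZZ/2$. In other words, for $d=2$ the action of $Sp(n)\subset SU(2n)$ on $2n$ copies of a complex band has $\nu$ equal to the Chern number modulo $2$.

\subsection{Three spatial dimensions}

\begin{theorem}\label{thm:3d}
Let $d=3$. If $\nu=1$, the band action has a global anomaly, and so does its stack with any on-site action. If $\nu=0$, then after adding on-site fermionic modes there is a symmetric quadratic Hamiltonian with a gapped ground state.
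\end{theorem}

\begin{proof}
The first statement follows from Proposition~\ref{prop:band} and Theorem~\ref{thm:anomaly}.

By \eqref{eq:PV}, $KO_4(C^*_\RR(\ZZ^3))=\ZZ\oplus(\ZZ/2)^3\oplus\ZZ/2$, and $\nu$ is the last component. So the kernel of $\nu$ is generated by the on-site fundamental representation and by $2n$ copies of Chern bands which depend on only two momenta. Each of these has an orthogonal complex structure commuting with $Sp(n)$. If $\nu=0$, the same is therefore true of the range of $\pi(1)$, after adding on-site fundamental modes.

Similarly $KO_0(C^*_\RR(\ZZ^3))=\ZZ$. So the range of $1-\pi(1)$ becomes free of even rank after adding neutral modes, and then it also has a complex structure. The isomorphisms involved can be chosen orthogonal and smooth in momentum. We obtain $J_0\in\CB$ which commutes with the action and satisfies $J_0^*=-J_0$, $J_0^2=-1$. The quadratic Hamiltonian with single-particle generator $J_0$ is symmetric, and its Fock vacuum is gapped.
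\end{proof}

Now consider two complex fermionic modes per site of $\ZZ^3$, with the Bloch Hamiltonian \eqref{eq:weyl}. It has exactly two Weyl points, at $k=(0,0,\pm\pi/2)$. Put
$$
m(k)=2-\sum_j\cos k_j,\qquad
D(k)=\Bigl(m(k)^2+\sum_j\sin^2k_j\Bigr)^{1/2},\qquad
\Delta(k)=\frac{\bigl(h(k)+i\sin k_3\bigr)\sigma_1}{D(k)} .
$$
The function $D$ has no zeros, so $\Delta$ is analytic and its kernel decays exponentially. Define an antilinear operator on single-particle wave functions by $(Jv)(k)=\Delta(k)\overline{v(-k)}$.

\begin{proposition}\label{prop:weyl}
The operators $i$ and $J$ define a band action of $SU(2)$ which commutes with the Hamiltonian \eqref{eq:weyl} and has $\nu=1$.
\end{proposition}

\begin{proof}
We have $h^2+\sin^2k_3=D^2$ and $\sigma_1\overline{h(-k)}=-h(k)\sigma_1$. Hence $\Delta$ is unitary, and
$$
\Delta(k)\overline{\Delta(-k)}=\frac{(h+i\sin k_3)(-h+i\sin k_3)}{D^2}=-1,\qquad
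\Delta(k)\overline{h(-k)}=-h(k)\Delta(k).
$$
The first identity says $J^2=-1$, so $i$ and $J$ generate a unital $*$-representation of $\HH$. The second says that $J$ commutes with $ih$.

To compute $\nu$ we use the sign of Fu, Kane and Mele \cite{FKM},
$$
\prod_{k=-k}\frac{\operatorname{Pf}\Delta(k)}{\sqrt{\det\Delta(k)}},
$$
where the square root is chosen continuously on the momentum torus. This sign is an invariant of quaternionic bands and is multiplicative under direct sums. It equals $1$ for bands independent of one of the momenta, and hence on the kernel of $\nu$. In our case $\det\Delta=1$, and at the eight points with $k=-k$ we have $\Delta=\operatorname{sgn}(m)\,i\sigma_2$. Among these points, $m$ is negative only at $k=0$. The sign is therefore $-1$, and $\nu=1$.
\end{proof}

This $SU(2)$ is generated by the particle number and by the pairing charge $\frac12\sum_kc_k^\dagger\Delta(k)c_{-k}^\dagger$ together with its adjoint. One may add any symmetric interaction to \eqref{eq:weyl}, of any strength, and any further spins and fermions in on-site representations. By Theorem~\ref{thm:ground} the system remains gapless, and in the translation-invariant case Theorem~\ref{thm:thermal} bounds its entropy from below.

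\subsection{Two spatial dimensions}

Let $\Theta$ be the antilinear automorphism which fixes all Majorana operators. In terms of complex fermions it is the particle-hole conjugation $c\mapsto c^\dagger$, $i\mapsto-i$. It commutes with every band action. Proposition~\ref{prop:band} and Theorem~\ref{thm:ground}(2) give the following.

\begin{corollary}\label{cor:2d}
Let $Sp(n)$ act on $2n$ copies of a two-dimensional band of odd Chern number, and trivially on the remaining modes. Then every gapped ground state of an $Sp(n)$-symmetric Hamiltonian breaks $\Theta$.
\end{corollary}

For $n=1$ this is a lattice form of the symmetry-enforced gaplessness predicted in \cite{WS}. For $n=2$, where $Sp(2)=Spin(5)$, it is a fermionic form of the corresponding prediction for the deconfined critical point \cite{WNMXS}. The antiunitary symmetry is needed: filling the band gives a gapped symmetric state. This agrees with Theorem~B, since $\pi_3(Sp(n))$ has no torsion.

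\appendix

\section{Proof of the locality estimates}\label{app:LR}

\begin{proof}[Proof of Lemma~\ref{lem:LR}]
Truncating $a$ and $b$ to disjoint balls of radius $|x-y|/3$ gives
$$
\|[a,b]\|\leq C\br{x-y}^{-k'}\|a\|_{x,k'}\|b\|_{y,k'} .
$$
For $r\geq2|x-y|$, truncating both to radius $r/2$ shows that $[a,b]$ is within $C\br r^{-k'}\|a\|_{x,k'}\|b\|_{y,k'}$ of $\CA(B_r(x))$. With $k'=2k$, these two bounds give \eqref{eq:comm}.

For \eqref{eq:LR}, take $k'$ large and rescale time so that $\sup\|F\|_{k'}\leq1$. Let $t_0$ be the rescaled duration. We must bound the distance from $\alpha_{s,t}(a)$ to $\CA(B_r(x))$. For $r\leq C_0\br{t_0}^2$ the trivial bound suffices.

For larger $r$, replace $a$ by $E_{B_{r/2}(x)}a$, at a cost $Cr^{-k}\|a\|_{x,k}$. Let $F'$ consist of those terms $E_{B_{\sqrt r}(y)}F_y$ for which $B_{\sqrt r}(y)\subseteq B_r(x)$. Its flow $\alpha'$ preserves $\CA(B_r(x))$. By Duhamel's formula,
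$$
\|\alpha_{s,t}(a)-\alpha'_{s,t}(a)\|\leq t_0\sup_{s'}\bigl\|\delta_{F-F'}\,\alpha'_{s',t}(a)\bigr\| .
$$
The tails of the terms $F_y$ beyond radius $\sqrt r$ contribute at most $Cr^{d-k'/2}\|a\|$ to the supremum.

The omitted truncated terms which meet $B_r(x)$ lie at distance at least $r/4$ from the support of $a$. To bound them, write each term of $F'$ as a telescoping sum of pieces $\Psi_Z$ supported in balls $Z$ of radius at most $\sqrt r$. The sums $\sum_{Z\ni y}|Z|\,\|\Psi_Z\|\,e^{\operatorname{diam}Z/\sqrt r}$ are bounded independently of $y$ and $r$. The Lieb-Robinson bound with exponential weight \cite{BR,NSY} then shows that these terms contribute at most $Cr^{2d}e^{Ct_0-\sqrt r/4}\|a\|$.

Since $t_0\leq\sqrt{r/C_0}$, the total error is $O(r^{-k})\|a\|$ when $k'$ and $C_0$ are large.
\end{proof}

\section{Proof of the entropy bound}\label{app:entropy}

The induction follows the proof that entanglement cost is faithful in \cite{YHHS}.

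\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $S_m$ be the least entropy of an output of $\CN_*^{\otimes m}$, with $S_0=0$. By concavity it is attained on a pure input. Let $\sigma$ be the marginal of this input on the first factor, and choose $u=u_k$ with $|\Tr\sigma u|\leq\frac12$. In the first copy of $\CN_*$, replace the Kraus operators $K^{-1/2}$ and $K^{-1/2}u$ by the four operators $(4K)^{-1/2}(1+i^ju)$, $j=0,\ldots,3$. This does not change the channel.

The Kraus operators of the first copy express the output as the average of an ensemble. Each member of it is $\id\otimes\CN_*^{\otimes(m-1)}$ applied to a pure state. Its entropy equals that of the environment of $\CN_*^{\otimes(m-1)}$, which is at least $S_{m-1}$ by concavity. Hence $S_m\geq S_{m-1}+\chi$, where $\chi$ is the Holevo quantity of the ensemble.

The Holevo quantity does not increase on restricting to the first factor. The four new operators have total probability $2/K$, so $\chi\geq(2/K)\chi'$, where $\chi'$ is the Holevo quantity of the ensemble with unnormalized members
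$$
\sigma_j=\tfrac18(1+i^ju)\,\sigma\,(1+i^ju)^*,\qquad p_j=\Tr\sigma_j,\qquad\bar\sigma=\sum_j\sigma_j .
$$
Now $\sum_ji^{-j}\sigma_j=\frac12u\sigma$ has trace norm $\frac12$, whereas $|\sum_ji^{-j}p_j|\leq\frac14$. Therefore $\sum_j\|\sigma_j-p_j\bar\sigma\|_1\geq\frac14$, and Pinsker's inequality gives $\chi'\geq\frac1{32}$. Thus $S_m\geq S_{m-1}+1/16K$.
\end{proof}

\end{document}
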